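\documentclass[journal]{IEEEtran}
\usepackage{amsmath,amssymb,amsthm,cite}
\newcommand{\eps}{\varepsilon}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\Mp}{M_{\mathrm p}}
\newcommand{\Me}{M_{\mathrm e}}
\newtheorem{thm}{Theorem}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{definition}{Definition}
\theoremstyle{remark}
\newtheorem{example}{Example}
\newtheorem{remark}[thm]{Remark}

\begin{document}
\title{Second-Order Asymptotics of\\ Sequential Coin Weighing}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the classical problem of finding the counterfeit coins among $n$ coins with a spring scale. It has been known since the 1960s that $(2+o(1))n/\log_2 n$ weighings are necessary and sufficient if they must be fixed in advance. For sequential strategies, which choose each weighing after seeing the earlier readings, the classical lower bound is smaller by a factor of two. We close this gap and also determine the second-order term: the optimal number of sequential weighings is $2n/(\log_2 n+\log_2\log_2 n+O(1))$. Adaptivity therefore gains nothing in the first-order term, but it does gain in the second. The upper bound is attained by a deterministic polynomial-time strategy that never errs. The lower bound holds for randomized strategies with any fixed error probability $\eps<1$ under a probabilistic constraint on the number of weighings, and it acquires a factor $1-\eps$ under an expectation constraint. We obtain the analogous expansion when the number $k\le n^{\theta}$ of counterfeit coins is known, where $\theta<1$. Two versions of Mastermind serve as examples.
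\end{abstract}

\section{Introduction}
{\em Coin weighing} is among the oldest problems of combinatorial search. We are handed a pile of coins, each either genuine or counterfeit, and the two kinds have different known weights. We may put any subset of the coins on a spring scale, and we wish to classify every coin with as few weighings as possible. The same problem appears in pooled screening as {\em quantitative group testing}, in multiple-access communication as signature coding for the adder channel, and in optimization as the query complexity of the function {\sc OneMax}.

In mathematical terms, there is an unknown vector $x\in\{0,1\}^n$, and a weighing of a set $A$ returns $\sum_{i\in A}x_i$. A strategy is {\em non-adaptive} if all the sets are chosen beforehand. It is {\em sequential} if each set may depend on the earlier readings.

The non-adaptive problem~\cite{SS63} was solved to first order long ago. Here and throughout, logarithms are to base $2$. Erd\H{o}s and R\'enyi~\cite{ER63} proved that $(2-o(1))n/\log n$ weighings are needed. The reason is that the reading of a fixed set typically falls among about $\sqrt n$ values, so it carries about $\frac12\log n$ bits. Lindstr\"om~\cite{Lin65} and Cantor and Mills~\cite{CM66} gave matching constructions.

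This argument fails for sequential strategies. Given the past readings, the coins are dependent, and a well-chosen set can have a reading that is spread over many more than $\sqrt n$ values. What survives is the counting bound $n/\log(n+1)$. The best sequential bounds known to us are this one and the non-adaptive upper bound; see~\cite{Aigner,Bshouty,Doerr}. They differ by a factor of two, which leaves open whether adaptivity helps, and by how much.

\subsection{Main Contributions}
We answer this question up to the second-order term. The optimal number of sequential weighings is
\[
\frac{2n}{\log n}-\frac{2n\log\log n}{\log^2 n}+O\Big(\frac{n}{\log^2 n}\Big).
\]
The lower bound doubles the counting bound. The upper bound is smaller than what any non-adaptive strategy can achieve. We also prove a corresponding result for a known number of counterfeit coins.

The lower bound resembles the converse that Li and Tan~\cite{LT20} used for sequential hypothesis testing. One changes measure at the stopping time, and then replaces the stopped log-likelihood ratio by its running maximum, so that the stopping rule drops out. In~\cite{LT20} both hypotheses are given, and the maximum is controlled by a central limit theorem. Here we are free to design the second hypothesis. We let an online predictor generate the readings. Each reading that surprises the predictor uses up part of a fixed potential, and this bounds the running maximum with probability one, whatever the strategy. As in~\cite{LT20}, we treat both a probabilistic and an expectation constraint on the sample size.

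The lower bound leaves room for readings with a spread of order $\sqrt{n\log n}$, and our strategy attains this order. It proceeds in blocks of weighings. Each block is deliberately given more coins than it can identify. The resulting ambiguity is arranged so that a single unknown bit is copied into as many as $\Theta(\log n)$ coins. In the next block these copies add up coherently, and the ambiguous bits are read off without any further weighings.

\subsection{Related Works}
We describe the closest results in combinatorial search first, and then the ideas that we borrow from information theory.

The constructions in~\cite{Lin65,CM66} use $2n/(\log n-\log\log n+O(1))$ weighings. For a known number $k$ of counterfeit coins, Djackov~\cite{Djackov} proved the non-adaptive lower bound of about $2k\log(n/k)/\log k$. Bshouty~\cite{Bshouty} attained this number to first order for $k=o(n)$, $k\to\infty$, with a polynomial-time sequential strategy. The counting bound is again half as large. Random non-adaptive designs for $k=\Theta(n)$ are analyzed in~\cite{Alaoui}, and noisy readings in~\cite{LSLM26}. Mastermind and related query games are studied in~\cite{Chvatal,JP19,Martinsson}. Our basic block (Lemma~\ref{lem:block}) is a variant of Lindstr\"om's construction in the Fourier form of~\cite{Bshouty}. The halving procedure in Section~\ref{sec:sparse} also comes from~\cite{Bshouty}.

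On the information-theoretic side, a converse by comparison with an auxiliary output law is a meta-converse in the sense of~\cite{PPV10}. Our predictor is an iterated I-projection~\cite{Csiszar}, and its analysis is the relative entropy potential argument of online learning~\cite{KW97}. Resolving a receiver's ambiguity cooperatively in a later block is due to Gaarder and Wolf~\cite{GW75} and Cover and Leung~\cite{CL81}, and backward decoding to Willems and van der Meulen~\cite{WM85}. The idea that feedback can be worth $\frac12\log\log K$ on a channel with $K$ users comes from the Gaussian multiple-access channel; see Kramer~\cite{Kramer} and, for converse bounds, Kramer and Gastpar~\cite{KG06}. Those users hold long messages and send real numbers, whereas a coin holds one bit and is either on the scale or off it. Finally, we suppress interference with correlation-immune functions~\cite{XM88}. The way in which the copies are created and used (Lemma~\ref{lem:copy} and Section~\ref{sec:upper}) is, to our knowledge, new.

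\section{Problem Setup}
Write $[n]=\{1,\ldots,n\}$ and
\[
\Lambda(s)=\log s+\log\log s .
\]
We identify $x\in\{0,1\}^n$ with its support, and we call $x(A)=\sum_{i\in A}x_i$ the {\em weight} of $A\subseteq[n]$. Let $\cC\subseteq\{0,1\}^n$ be the family of admissible configurations. The two main cases are $\cC_n=\{0,1\}^n$ and $\cC_{n,k}=\{x:x([n])=k\}$.

Let $X$ be uniform on $\cC$, and let $U$ be an independent random seed. At time $t$, a {\em strategy} chooses a set $A_t$ as a function of $(U,Y_1,\ldots,Y_{t-1})$ and observes $Y_t=X(A_t)$. It halts at a stopping time $T\ge0$ of these observations, and outputs an estimate $\hat X$ that is a function of $(U,Y_1,\ldots,Y_T)$. The event $T=\infty$ counts as an error. We put $A_t=\emptyset$ for $t>T$, and we extend the rules of the strategy arbitrarily to sequences of readings that cannot occur.

\begin{definition}
Let $M(\cC)$ be the least $m$ for which some deterministic strategy identifies every $x\in\cC$ with at most $m$ weighings. For $\eps\in[0,1)$, the optimal number of weighings under the {\em probabilistic constraint}, denoted by $\Mp(\cC,\eps)$, is the least integer $m$ for which some strategy satisfies
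\[
\PP(\hat X=X,\ T\le m)\ge1-\eps .
\]
\end{definition}

\begin{definition}
For $\eps\in[0,1)$, the optimal number of weighings under the {\em expectation constraint}, denoted by $\Me(\cC,\eps)$, is the infimum of $\E[T]$ over all strategies with $\PP(\hat X=X)\ge1-\eps$.
\end{definition}

A strategy may give up at time $0$ with probability $\eps$. Hence
\begin{equation}\label{eq:trivial}
\Mp(\cC,\eps)\le M(\cC),\qquad \Me(\cC,\eps)\le(1-\eps)M(\cC).
\end{equation}
It therefore suffices to bound $M$ from above, and $\Mp$ and $\Me$ from below. Constants implied by $O(\cdot)$ depend at most on $\eps$, unless we say otherwise.

\section{Main Results}
We begin with the case in which nothing is known about the number of counterfeit coins.

\begin{thm}\label{thm:dense}
Fix $\eps\in[0,1)$. As $n\to\infty$, each of $M(\cC_n)$, $\Mp(\cC_n,\eps)$ and $\Me(\cC_n,\eps)/(1-\eps)$ equals
\begin{equation}\label{eq:dense}
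\frac{2n}{\log n+\log\log n+O(1)} .
\end{equation}
The upper bound on $M(\cC_n)$ is attained by a strategy that runs in time polynomial in $n$.
\end{thm}

Theorem~\ref{thm:dense} is proved in Section~\ref{sec:dense}. The next theorem, proved in Section~\ref{sec:sparse}, covers a known number of counterfeit coins.

\begin{thm}\label{thm:sparse}
Fix $\eps\in[0,1)$. Uniformly over $4\le k\le n/2$, each of $M(\cC_{n,k})$, $\Mp(\cC_{n,k},\eps)$ and $\Me(\cC_{n,k},\eps)/(1-\eps)$ equals
\begin{equation}\label{eq:sparse}
\frac{2\log\binom nk}{\log k+\log\log k}+O\Big(\frac{k\log n}{\log^2k}\Big).
\end{equation}
\end{thm}

\begin{remark}
When $X$ is uniform on $\cC_n$, the reading of a fixed set has variance at most $n/4$, and hence entropy at most $\frac12\log n+O(1)$. A non-adaptive strategy that never errs thus needs at least $2n/(\log n+O(1))$ weighings~\cite{Pippenger}. Together with~\cite{Lin65} and Theorem~\ref{thm:dense}, this shows that adaptivity saves $\Theta(n\log\log n/\log^2n)$ weighings. We have not optimized the $O(1)$ term in~\eqref{eq:dense}, and our strategy gains only for very large $n$.
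\end{remark}

\begin{remark}
The ratio of the remainder in~\eqref{eq:sparse} to the main term is $O(1/\log k+1/\log(n/k))$. So Theorem~\ref{thm:sparse} gives the first-order term whenever $k\to\infty$ and $k=o(n)$. If also $k\le n^\theta$ for a fixed $\theta<1$, then~\eqref{eq:sparse} becomes $2\log\binom nk/(\Lambda(k)+O_\theta(1))$, which includes the second-order term. For $k=\Theta(n)$ the remainder is too large to be useful. Proposition~\ref{prop:converse} below still gives the lower bound $(2-o(1))\log\binom nk/\log k$ there, but we do not determine the second-order term.
\end{remark}

\subsection{Examples}
In black-peg Mastermind the secret is a word of length $n$ over $q$ colors. Each guess is such a word, and the answer is the number of positions in which it agrees with the secret.

\begin{example}[Two Colors]
Let $q=2$, and view a guess as a set $A\subseteq[n]$. The answer is $2x(A)-x([n])+n-|A|$. After one query that reveals $x([n])$, guesses and weighings are interchangeable. The optimal number of guesses is therefore given by~\eqref{eq:dense}, both in the worst case and in expectation. The optimal expected number is the unrestricted black-box complexity of {\sc OneMax}, which~\cite{Doerr} locates between $(1-o(1))n/\log n$ and $(2+o(1))n/\log n$.
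\end{example}

\begin{example}[Many Colors]
Represent a word $x\in[q]^n$ by the $n$-element set $\{(i,x_i):i\in[n]\}\subseteq[n]\times[q]$. A guess is then a weighing. There are $q^n=(qn/n)^n$ secrets, so Proposition~\ref{prop:converse} applies with $k=n$. Uniformly in $q\ge2$, it shows that the expected number of guesses is at least $2n\log q/(\Lambda(n)+O(1))$. For fixed $q$, Jiang and Polyanskii~\cite{JP19} proved that $(2+o(1))n\log q/\log n$ non-adaptive guesses determine the secret. This is therefore also the optimal number of sequential guesses for every fixed $q$.
\end{example}

\section{Proof of Theorem~\ref{thm:dense}}\label{sec:dense}
Section~\ref{sec:tools} collects three tools for the construction. The upper and lower bounds are proved in Sections~\ref{sec:upper} and~\ref{sec:lower}.

\subsection{Auxiliary Tools}\label{sec:tools}
For $I\subseteq[d]$ and $\omega\in\F_2^d$, let $\chi_I(\omega)=(-1)^{\sum_{l\in I}\omega_l}$. A {\em block of order $d$} is a set $J$ of coins in which each $i\in J$ has been given a {\em home} $I_i\subseteq[d]$ and a {\em profile} $\Pi_i\subseteq\F_2^{I_i}$. Define
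\[
f_i(\omega)=\begin{cases}\chi_{I_i}(\omega)&\text{if }\omega|_{I_i}\in\Pi_i,\\ -\chi_{I_i}(\omega)&\text{otherwise,}\end{cases}
\]
and let $\hat f_i(I)=2^{-d}\sum_{\omega}f_i(\omega)\chi_I(\omega)$. The empty profile gives $f_i=-\chi_{I_i}$, and the full profile gives $f_i=\chi_{I_i}$.

\begin{lemma}\label{lem:block}
For any block of order $d$, there are $2^d+1$ non-adaptive weighings that determine all the numbers
\[
F(I)=\sum_{i\in J}x_i\hat f_i(I),\qquad I\subseteq[d].
\]
For nonempty $I$, the following is a congruence of integers modulo $2^{|I|-1}$:
\begin{equation}\label{eq:cong}
2^{|I|-1}\Big(F(I)-\sum_{i:I_i\supsetneq I}x_i\hat f_i(I)\Big)\equiv\sum_{i:I_i=I}|\Pi_i|\,x_i .
\end{equation}
Moreover, $\hat f_i(I)=0$ if $I\subsetneq I_i$ and $\Pi_i+v=\Pi_i$ for some $v\in\F_2^{I_i}$ with $\chi_{I_i\setminus I}(v)=-1$.
\end{lemma}
\begin{proof}
Weigh $J$, and for each $\omega$ weigh $J_\omega=\{i\in J:f_i(\omega)=1\}$. Then $\sum_{i\in J}x_if_i(\omega)=2x(J_\omega)-x(J)$ is known for every $\omega$, and $F$ is its Fourier transform.

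The function $f_i$ depends only on the coordinates in $I_i$, so $\hat f_i(I)=0$ unless $I\subseteq I_i$. For $I\subseteq I_i$ we have
\begin{equation}\label{eq:fhat}
\hat f_i(I)=2^{1-|I_i|}\sum_{\omega\in\Pi_i}\chi_{I_i\setminus I}(\omega)-\mathbf 1\{I=I_i\}.
\end{equation}
In particular, $2^{|I|-1}\hat f_i(I)=|\Pi_i|-2^{|I|-1}$ when $I=I_i$, which proves~\eqref{eq:cong}. Under the hypothesis of the last claim, the substitution $\omega\mapsto\omega+v$ shows that the sum in~\eqref{eq:fhat} equals its own negative.
\end{proof}

The second tool is a form of the Gilbert--Varshamov bound. It supplies profiles that do not interfere with nearby homes.

\begin{lemma}\label{lem:gv}
Let $a$ and $h$ be positive integers with $a\le|I|$ and $(|I|+1)^h<2^a$. There is a subspace $V\subseteq\F_2^I$ of dimension $a$ such that every $R\subseteq I$ with $1\le|R|\le h$ has $\chi_R(v)=-1$ for some $v\in V$.
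\end{lemma}
\begin{proof}
There are at most $(|I|+1)^h$ such sets $R$. Each has $\chi_R(v)=-1$ for exactly half of all vectors $v$. So we can greedily pick a vector that handles at least half of the sets not yet handled. After $a$ steps no set remains. Let $V$ be any $a$-dimensional subspace containing the chosen vectors.
\end{proof}

The third tool creates the copies. It says that once a certain sum is known, each unknown bit $g_w$ is an affine function of two other bits, regardless of the carries.

\begin{lemma}\label{lem:copy}
Let $z_0,\ldots,z_{3W-1}$ and $g_0,\ldots,g_{W-1}$ be bits, and let
\begin{equation}\label{eq:u}
u=\Big(\sum_{l=0}^{3W-1}2^lz_l+3\sum_{w=0}^{W-1}8^wg_w\Big)\bmod 8^W .
\end{equation}
For each $w$ there are $\alpha_w,\beta_w\in\{-1,0,1\}$ and $\kappa_w\in\mathbb Z$, depending only on $u$, such that
\[
g_w=\alpha_wz_{3w+1}+\beta_wz_{3w+2}+\kappa_w .
\]
\end{lemma}
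\begin{proof}
Let $u_w$ be the $w$th octal digit of $u$. Subtracting $3\sum_w8^wg_w$ from $u$ digit by digit gives
\[
z_{3w}+2z_{3w+1}+4z_{3w+2}\equiv u_w-3g_w-b_w\pmod 8,
\]
where $b_w\in\{0,1\}$ is the borrow. Put $\zeta=z_{3w+1}+2z_{3w+2}$ and $p=\lfloor u_w/2\rfloor$. The possible values of $\zeta$ modulo $4$ are as follows.
\[
\begin{array}{c|cc}
 &g_w=0&g_w=1\\ \hline
u_w\text{ even}&p,\ p-1&p-2\\
u_w\text{ odd}&p&p-1,\ p-2
\end{array}
\]
Thus $(z_{3w+1},z_{3w+2})$ is one of three known, distinct vertices of the unit square. One value of $g_w$ corresponds to a single vertex $\xi$, and the other value to two vertices $\xi'$ and $\xi''$.

It suffices to find an affine function $\phi$ of the required form with $\phi(\xi)=1$ and $\phi(\xi')=\phi(\xi'')=0$, for then $g_w$ equals $\phi$ or $1-\phi$. For $s=1,2$, let $\ell_s$ be the indicator that the $s$th coordinate agrees with that of $\xi$. This is either the coordinate itself or one minus it. If $\xi'$ and $\xi''$ agree in coordinate $s$, then $\xi$ differs from them there, and we take $\phi=\ell_s$. Otherwise $\xi'$ and $\xi''$ are opposite vertices, both adjacent to $\xi$, and we take $\phi=\ell_1+\ell_2-1$.
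\end{proof}

\subsection{Upper Bound on the Number of Weighings}\label{sec:upper}
Let $N(m)$ be the largest $n$ with $M(\cC_n)\le m$. A strategy for $n$ coins also works for fewer coins. Treating two piles separately shows that $N(m+m')\ge N(m)+N(m')$. The main step is to prove that, for an absolute constant $c$ and all large $j$,
\begin{equation}\label{eq:power}
N(2^j)\ge2^j\Big(\frac j2+\log j-c\Big).
\end{equation}

\subsubsection{Parameters}
Put
\[
h=\lceil j^{2/3}\rceil,\qquad r=\lfloor\log(j/60)\rfloor,\qquad W=2^{r+1},
\]
so that $3W\le j/10$. We use one block of each order $d=d_0,\ldots,j-1$, in increasing order, where $d_0=\lceil j/2\rceil$. For large $j$, the total number of weighings is
\[
\sum_{d=d_0}^{j-1}(2^d+1)=2^j-2^{d_0}+j-d_0\le2^j .
\]
Let $\cW_d=\{I\subseteq[d]:\big||I|-d/2\big|\le h/2\}$. By Hoeffding's inequality, for large $j$,
\begin{equation}\label{eq:window}
|\cW_d|\ge\big(1-2\exp(-h^2/(2d))\big)2^d\ge(1-1/j)2^d .
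\end{equation}
For $I\in\cW_d$, put $a_I=|I|-1-3W$. For large $j$ we have $|I|\ge j/5+1$, so $a_I\ge j/10$ and $(|I|+1)^h<2^{a_I}$. Let $V_I\subseteq\F_2^I$ be the subspace of dimension $a_I$ given by Lemma~\ref{lem:gv}. It has $2\cdot8^W$ cosets.

Finally, fix pairwise disjoint sets $O_{\tau,l}\subseteq\{0,\ldots,W-1\}$ with $|O_{\tau,l}|=2^l$, for $\tau\in\{0,1\}$ and $0\le l<r$. This is possible because $2(2^r-1)\le W$.

\subsubsection{The blocks}
In block $d$, each $I\in\cW_d$ is the home of the following {\em new} coins, which have not been weighed before. We use the same symbol for a coin and its value.
\begin{itemize}
\item There are $a_I$ {\em low} coins, with arbitrary profiles of sizes $1,2,4,\ldots,2^{a_I-1}$.
\item There are $3W$ {\em high} coins $z_0,\ldots,z_{3W-1}$. The profile of $z_l$ is a union of $2^l$ cosets of $V_I$.
\item If $d<j-1$, there are $2r$ {\em extra} coins $e_{\tau,l}$. The profile of $e_{\tau,l}$ is a union of $3\sum_{w\in O_{\tau,l}}8^w$ cosets of $V_I$.
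\end{itemize}
If $d>d_0$, the block also contains some of the high coins of block $d-1$. We call them {\em relay} coins and specify them below. For now we need only that each relay coin has an empty or full profile.

For a given $I$, set $g_w=e_{\tau,l}$ if $w\in O_{\tau,l}$. Set $g_w=0$ for all other $w$, and for all $w$ in the last block. Let $u_I$ be the number~\eqref{eq:u} formed from these bits and the high coins with home $I$.

\subsubsection{What is known after a block}
We claim that the readings of block $d$ determine all its low coins and all the numbers $u_I$, $I\in\cW_d$.

Go through $\cW_d$ in order of decreasing size. Fix $I$, and consider a coin $i$ with $I_i\supsetneq I$. If it is a relay coin, then $f_i=\pm\chi_{I_i}$, so $\hat f_i(I)=0$. If it is a new high or extra coin, then $I_i\in\cW_d$, so $1\le|I_i\setminus I|\le h$. Its profile is invariant under $V_{I_i}$, and Lemmas~\ref{lem:block} and~\ref{lem:gv} give $\hat f_i(I)=0$ again. If it is a low coin, its value is known by induction. So we can compute the left side of~\eqref{eq:cong}.

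On the right side, a relay coin with home $I$ has $|\Pi_i|\in\{0,2^{|I|}\}$ and contributes nothing modulo $2^{|I|-1}$. Since $2^{|I|-1}=2^{a_I}8^W$, the residue of the right side is
\[
B_I+2^{a_I}u_I ,
\]
where $B_I<2^{a_I}$ is the integer whose binary digits are the low coins with home $I$. This determines $B_I$ and $u_I$, and the claim follows.

\subsubsection{The relay coins}
Let $d<j-1$, $I\in\cW_d$ and $\tau\in\{0,1\}$. As $u_I$ is known, so are the coefficients in Lemma~\ref{lem:copy}. Since $g_w=e_{\tau,l}$ for each of the $2^l$ indices $w\in O_{\tau,l}$, the lemma gives
\begin{align}
v_{I,\tau}&:=\sum_{l=0}^{r-1}\sum_{w\in O_{\tau,l}}(\alpha_wz_{3w+1}+\beta_wz_{3w+2})\notag\\
&\phantom{:}=\sum_{l=0}^{r-1}2^le_{\tau,l}-\sum_{l=0}^{r-1}\sum_{w\in O_{\tau,l}}\kappa_w .\label{eq:relay}
\end{align}
The last sum is known. Hence $v_{I,\tau}$ determines the $r$ bits $e_{\tau,0},\ldots,e_{\tau,r-1}$.

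Each high coin appears in at most one of the forms $v_{I,\tau}$, and there with a coefficient in $\{-1,0,1\}$. Those with a nonzero coefficient are the relay coins of block $d+1$. A coin of $v_{I,\tau}$ receives the home
\[
I^{(\tau)}=\begin{cases}I&\text{if }\tau=0,\\ I\cup\{d+1\}&\text{if }\tau=1.\end{cases}
\]
It receives the full profile if its coefficient is $1$, and the empty profile if its coefficient is $-1$. The sets $I^{(\tau)}$ are distinct. So the total contribution of the relay coins to $F(I^{(\tau)})$ in block $d+1$ is exactly $v_{I,\tau}$.

\subsubsection{Backward decoding}
The last block has no extra coins. There the binary digits of $u_I$ are the high coins, so all its new coins are known.

Suppose that all new coins of block $d+1$ are known. Subtracting their contribution from $F(I^{(\tau)})$ leaves $v_{I,\tau}$. By~\eqref{eq:relay} we obtain all the extra coins of block $d$. Then~\eqref{eq:u} gives its high coins, and its low coins are known already. By downward induction, every coin is identified.

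\subsubsection{Counting}
The family $\cW_d$ is closed under complementation, so its members have average size $d/2$. Each $I\in\cW_d$ is home to $|I|-1$ low and high coins, and to $2r$ extra coins if $d<j-1$. By~\eqref{eq:window}, the number of coins is at least
\begin{align*}
&\Big(1-\frac1j\Big)\bigg(\sum_{d=d_0}^{j-1}2^d\Big(\frac d2-1\Big)+2r\sum_{d=d_0}^{j-2}2^d\bigg)\\
&\quad=\Big(1-\frac1j\Big)\Big(2^j\Big(\frac j2-2+r\Big)-O(j2^{j/2})\Big).
\end{align*}
Here we used $\sum_{d=0}^{j-1}d\,2^d=(j-2)2^j+2$. Since $r\ge\log j-7$, this proves~\eqref{eq:power}.

It remains to pass to general $n$. Let $\psi(j)=j/2+\log\max\{j,1\}$. After enlarging $c$, we have $N(2^j)\ge2^j(\psi(j)-c)$ for all $j\ge0$. Given $m\ge2$, let $j^*=\lfloor\log m\rfloor$ and expand $m$ in binary. The increments of $\psi$ are at most $3/2$, so superadditivity gives
\begin{align*}
N(m)&\ge m(\psi(j^*)-c)-\frac32\sum_{j\le j^*}2^j(j^*-j)\\
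&\ge m\Big(\frac12\log m+\log\log m-c'\Big),
\end{align*}
where $c'=c+9/2$. For large $n$, take $m=\lceil2n/(\Lambda(n)-2c'-2)\rceil$. Then $m\ge n/\log n$, so $\log m\ge\log n-\log\log n$ and $\log\log m\ge\log\log n-1$. It follows that $N(m)\ge m(\Lambda(n)/2-c'-1)\ge n$. Hence
\begin{equation}\label{eq:upper}
M(\cC_n)\le\frac{2n}{\Lambda(n)-O(1)} .
\end{equation}
Every block has order at most $\log m$. The profiles, the greedy search in Lemma~\ref{lem:gv} and the decoding therefore take time polynomial in $n$.

\subsection{Lower Bound on the Number of Weighings}\label{sec:lower}
We state the argument using the change-of-measure inequality of Li and Tan~\cite[Lemma~7]{LT20}, combined as in their converse with a passage to the running maximum. We include the short proof of the form that we need.

\begin{lemma}\label{lem:com}
Let $\PP$ and $\QQ$ be probability measures on a space with a filtration $(\mathcal F_t)_{t\ge0}$. Suppose that on each $\mathcal F_t$ the measure $\PP$ has a density $2^{S_t}$ with respect to $\QQ$, where $S_t=-\infty$ is allowed. For every stopping time $T$, event $E\in\mathcal F_T$, integer $m\ge0$ and $\gamma>0$,
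\[
\PP(E,T\le m)\le\gamma\,\QQ(E,T\le m)+\PP\Big(\max_{t\le m}S_t>\log\gamma\Big).
\]
\end{lemma}
\begin{proof}
The event $E\cap\{T=t\}\cap\{S_t\le\log\gamma\}$ lies in $\mathcal F_t$, so its $\PP$-probability is at most $\gamma\,\QQ(E,T=t)$. Sum over $t\le m$. On the rest of $E\cap\{T\le m\}$, some $S_t$ with $t\le m$ exceeds $\log\gamma$.
\end{proof}

\begin{prop}\label{prop:converse}
Let $4\le k\le n$, and let $\cC\subseteq\cC_{n,k}$ satisfy $H:=\log|\cC|\ge k\log(n/k)$. Put
\[
K=1+\sqrt{\frac\pi2k\log k},\qquad m_*=\Big(1-\frac1{\log k}\Big)\frac H{\log K}.
\]
Then every strategy satisfies, for every integer $m\ge0$,
\begin{equation}\label{eq:strong}
\PP(\hat X=X,\ T\le m)\le K^{m-m_*}.
\end{equation}
Consequently,
\begin{align}
\Mp(\cC,\eps)&\ge m_*-\log\frac1{1-\eps},\label{eq:lowp}\\
\Me(\cC,\eps)&\ge(1-\eps)m_*-2 .\label{eq:lowe}
\end{align}
Moreover, $m_*\ge2H/(\Lambda(k)+O(1))$ with an absolute constant.
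\end{prop}
\begin{proof}
Let $\lambda=1/\log k$, and let $D(\cdot\|\cdot)$ be the binary relative entropy in bits.

{\em The second hypothesis.} We maintain a probability vector $\mu_t$ on $[n]$ that is a function of $(U,Y_1,\ldots,Y_t)$. Let $\mu_0$ be uniform. Given $\mu_{t-1}$, put $p_t=\mu_{t-1}(A_t)$ and
\[
q_t(y)=\frac{2^{-\lambda kD(y/k\|p_t)}}{K_t},\qquad y\in\{0,\ldots,k\},
\]
where $K_t$ is the normalizing constant. If $0<p_t<1$, then after reading $Y_t$ we set
\[
\mu_t(i)=\begin{cases}\mu_{t-1}(i)\,\dfrac{Y_t/k}{p_t}&\text{if }i\in A_t,\\[2mm] \mu_{t-1}(i)\,\dfrac{1-Y_t/k}{1-p_t}&\text{if }i\notin A_t.\end{cases}
\]
If $p_t\in\{0,1\}$, then $q_t$ is the point mass at $kp_t$, and we set $\mu_t=\mu_{t-1}$.

The sum of a nonnegative unimodal function over the integers is at most its maximum plus its integral. Pinsker's inequality therefore gives
\begin{equation}\label{eq:norm}
K_t\le\sum_{y\in\mathbb Z}\exp\Big(-\frac{2\lambda(y-kp_t)^2}k\Big)\le1+\sqrt{\frac{\pi k}{2\lambda}}=K .
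\end{equation}

Let $\PP$ be the true law of $(X,U,Y_1,Y_2,\ldots)$. Under $\QQ$, let $(X,U)$ have the same law, but draw each $Y_t$ from $q_t$, without reference to $X$. Then $X$ is independent of everything that the strategy sees, so
\begin{equation}\label{eq:guess}
\QQ(\hat X=X,\ T\le m)\le2^{-H}.
\end{equation}

{\em The running maximum.} Under $\PP$ we have $\mu_t(i)>0$ for all $i\in X$ and all $t$. Indeed, $i\in X\cap A_t$ forces $Y_t\ge1$, and $i\in X\setminus A_t$ forces $Y_t\le k-1$, so the update never multiplies $\mu_{t-1}(i)$ by zero. In particular $p_t\in\{0,1\}$ forces $Y_t=kp_t$, and so $q_t(Y_t)>0$ in every case.

Let $\mathcal F_t=\sigma(X,U,Y_1,\ldots,Y_t)$. Under $\PP$ the readings are determined by $(X,U)$. Hence $\PP$ has a density $2^{S_t}$ with respect to $\QQ$ on $\mathcal F_t$, and $\PP$-almost surely
\[
S_t=\sum_{s=1}^t\log\frac1{q_s(Y_s)}=\sum_{s=1}^t\Big(\lambda kD\Big(\frac{Y_s}k\Big\|p_s\Big)+\log K_s\Big).
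\]
Consider the potential
\[
\Psi_t=\sum_{i\in X}\log\frac1{k\mu_t(i)} .
\]
We have $\Psi_0=k\log(n/k)\le H$. By the inequality of arithmetic and geometric means, $\prod_{i\in X}k\mu_t(i)\le\mu_t(X)^k\le1$, so $\Psi_t\ge0$. Under $\PP$, exactly $Y_t$ elements of $X$ lie in $A_t$. For $0<p_t<1$ this gives
\begin{align*}
\Psi_{t-1}-\Psi_t&=Y_t\log\frac{Y_t/k}{p_t}+(k-Y_t)\log\frac{1-Y_t/k}{1-p_t}\\
&=kD(Y_t/k\|p_t).
\end{align*}
For $p_t\in\{0,1\}$, both $\Psi_{t-1}-\Psi_t$ and $D(Y_t/k\|p_t)$ vanish. The divergences thus telescope, and~\eqref{eq:norm} yields
\[
\max_{t\le m}S_t\le\lambda H+m\log K\qquad\PP\text{-almost surely}.
\]

{\em The two constraints.} Apply Lemma~\ref{lem:com} with $E=\{\hat X=X\}$ and $\log\gamma=\lambda H+m\log K$. The last term in the lemma is zero, and by~\eqref{eq:guess} the other is at most $2^{-(1-\lambda)H}K^m=K^{m-m_*}$. This is~\eqref{eq:strong}, and~\eqref{eq:lowp} follows because $K\ge2$.

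If $\PP(\hat X=X)\ge1-\eps$, then $\PP(T>m)\ge1-\eps-K^{m-m_*}$ by~\eqref{eq:strong}. Summing over $0\le m\le\lfloor m_*\rfloor$ gives
\[
\E[T]\ge(1-\eps)m_*-\frac K{K-1}\ge(1-\eps)m_*-2 .
\]
Finally, $2\log K=\Lambda(k)+O(1)$ and $1/(1-\lambda)\le1+2/\log k$, which proves the last claim.
\end{proof}

To apply the proposition to $\cC_n$, represent $x\in\{0,1\}^n$ by the set $\{(i,x_i):i\in[n]\}\subseteq[n]\times\{0,1\}$. Weighing $A$ becomes weighing $A\times\{1\}$. We obtain a family of $n$-element subsets of a set of size $2n$, with $H=n=n\log(2n/n)$. So $m_*\ge2n/(\Lambda(n)+O(1))$. The additive constants in~\eqref{eq:lowp} and~\eqref{eq:lowe} are absorbed by the $O(1)$ term. Together with~\eqref{eq:trivial} and~\eqref{eq:upper}, this proves Theorem~\ref{thm:dense}.

\section{Proof of Theorem~\ref{thm:sparse}}\label{sec:sparse}
Put $L=\log k$. Binary search gives $M(\cC_{n,k})\le k\lceil\log n\rceil$, and $\log\binom nk\le k\log n$. So~\eqref{eq:sparse} is trivial for bounded $k$, and we assume that $k$ is large.

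\subsection{Upper Bound on the Number of Weighings}
We first record a standard consequence of Lemma~\ref{lem:block}; see~\cite{Lin65,Bshouty} for sharper statements of this kind.

\begin{lemma}\label{lem:radix}
Let $G_1,\ldots,G_s$ be disjoint sets of coins, and suppose that $x(G_i)\le c_i$ for known integers $1\le c_i\le L^2$. For large $k$, all the weights $x(G_i)$ can be found with at most
\[
\frac{2.2}L\sum_{i=1}^s\log(c_i+1)+O\Big(\frac k{L^2}\Big)
\]
weighings.
\end{lemma}
\begin{proof}
We use blocks of order $d=\lfloor\log(k/L^2)\rfloor$. In each block, go through the nonempty sets $I\subseteq[d]$. Assign the next unassigned sets $G_i$ to $I$ for as long as the product of their values $c_i+1$ is at most $2^{|I|-1}$. All coins of $G_i$ get the home $I$ and a common profile. Its size is the product of $c_{i'}+1$ over the sets $G_{i'}$ assigned to $I$ before $G_i$.

The right side of~\eqref{eq:cong} is then less than $2^{|I|-1}$, and its digits in the corresponding mixed radix are the weights of the sets assigned to $I$. The contribution of $G_i$ to any $F(I')$ depends only on $x(G_i)$. So we can decode the homes in order of decreasing size.

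Unless the sets run out, the sum of $\log(c_i+1)$ over the sets assigned to $I$ is at least $|I|-1-\log(L^2+1)$. This also holds trivially for $I=\emptyset$. In every block but the last, the total is therefore at least
\[
2^d\Big(\frac d2-1-\log(L^2+1)\Big)\ge(2^d+1)\frac L{2.2}
\]
for large $k$. The last block costs $2^d+1=O(k/L^2)$ weighings.
\end{proof}

The strategy maintains disjoint {\em parts} of known positive weight, starting from the single part $[n]$. At each level $t=0,\ldots,\lceil\log n\rceil-1$, it splits every part as evenly as possible and finds the weight of the first half. This also gives the weight of the second half, and halves of weight zero are discarded. In the end all parts are singletons, so $x$ is known.

If a part has weight $c$, its first half has weight at most $c$. If $c>L^2$, we weigh that half directly. This costs at most $k/L^2$ weighings per level. The other parts are handled as follows.

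\subsubsection{Levels $t<L$}
We apply Lemma~\ref{lem:radix}. There are at most $2^t$ parts, and their weights add up to at most $k$. By concavity,
\[
\sum_i\log(c_i+1)\le2^t\log(1+k/2^t)\le2\sqrt{k2^t}.
\]
The sum of these bounds over $t<L$ is $O(k)$. So these levels cost $O(k/L)$ weighings in total.

\subsubsection{Levels $t\ge L$}
Let $k_1$ be the number of parts of weight one. For the parts with $2\le c\le L^2$ we use Lemma~\ref{lem:radix}. Since $\log(c+1)\le0.8c$ for $c\ge2$, and $\Lambda(k)/L\to1$, they cost at most
\[
\frac{1.76(k-k_1)}L+O\Big(\frac k{L^2}\Big)\le\frac{2(k-k_1)}{\Lambda(k)}+O\Big(\frac k{L^2}\Big).
\]
The first halves of the parts of weight one are disjoint sets of weight $0$ or $1$, so they behave like $k_1$ single coins. If $k_1\le\sqrt k$, we weigh them one at a time, at a cost of $O(k/L^2)$. Otherwise we use Theorem~\ref{thm:dense}, at a cost of $2k_1/\Lambda(k_1)+O(k/L^2)$. In that case
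\[
\frac{2k_1}{\Lambda(k_1)}-\frac{2k_1}{\Lambda(k)}\le\frac{4k_1(\log(k/k_1)+1)}{L^2}=O\Big(\frac k{L^2}\Big).
\]
Each such level thus costs at most $2k/\Lambda(k)+O(k/L^2)$ weighings.

There are at most $\log(n/k)+1$ levels with $t\ge L$. Since $L+\log(n/k)=\log n$, we conclude that
\[
M(\cC_{n,k})\le\frac{2k\log(n/k)}{\Lambda(k)}+O\Big(\frac{k\log n}{L^2}\Big).
\]
As $k\log(n/k)\le\log\binom nk$, this and~\eqref{eq:trivial} give the upper bounds in Theorem~\ref{thm:sparse}.

\subsection{Lower Bound on the Number of Weighings}
Proposition~\ref{prop:converse} applies to $\cC_{n,k}$, because $H=\log\binom nk\ge k\log(n/k)$. It gives
\[
m_*\ge\frac{2H}{\Lambda(k)}-O\Big(\frac H{L^2}\Big),
\]
and $H\le k\log n$. The additive constants in~\eqref{eq:lowp} and~\eqref{eq:lowe} are also $O(k\log n/L^2)$, since $k\log n/L^2\ge k/L\ge2$. This proves Theorem~\ref{thm:sparse}.

\section{Conclusion and Future Work}
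We have determined the first two terms in the optimal number of sequential weighings on a spring scale. The leading constant is $2$, the same as for non-adaptive strategies. The benefit of adaptivity lies in the second-order term, where it amounts to $\frac12\log\log n+O(1)$ bits per weighing beyond the entropy of a fixed weighing.

Three questions remain. First, one may ask whether the $O(1)$ term in~\eqref{eq:dense} converges, and to what limit. Second, our lower bound has the same form for all $k\le n/2$, but we match its second-order term only for sparse configurations and for the full cube; the case $k=pn$ with $0<p<1/2$ is open. Third, our strategy relies on exact congruences, and it would be interesting to know whether the $\log\log n$ gain survives when the readings are noisy.

\begin{thebibliography}{99}
\bibitem{SS63} S.~S\"oderberg and H.~S. Shapiro, ``A combinatory detection problem,'' {\em Amer. Math. Monthly}, vol.~70, pp.~1066--1070, 1963.
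\bibitem{ER63} P.~Erd\H{o}s and A.~R\'enyi, ``On two problems of information theory,'' {\em Magyar Tud. Akad. Mat. Kutat\'o Int. K\"ozl.}, vol.~8, pp.~229--243, 1963.
\bibitem{Lin65} B.~Lindstr\"om, ``On a combinatorial problem in number theory,'' {\em Canad. Math. Bull.}, vol.~8, pp.~477--490, 1965.
\bibitem{CM66} D.~G. Cantor and W.~H. Mills, ``Determination of a subset from certain combinatorial properties,'' {\em Canad. J. Math.}, vol.~18, pp.~42--48, 1966.
\bibitem{Aigner} M.~Aigner, {\em Combinatorial Search}. Wiley--Teubner, 1988.
\bibitem{Bshouty} N.~H. Bshouty, ``Optimal algorithms for the coin weighing problem with a spring scale,'' in {\em Proc. Conf. Learning Theory (COLT)}, 2009.
\bibitem{Doerr} C.~Doerr, ``Complexity theory for discrete black-box optimization heuristics,'' in {\em Theory of Evolutionary Computation}. Springer, 2020.
\bibitem{LT20} Y.~Li and V.~Y.~F. Tan, ``Second-order asymptotics of sequential hypothesis testing,'' {\em IEEE Trans. Inf. Theory}, vol.~66, no.~11, 2020, arXiv:2001.04598.
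\bibitem{Djackov} A.~G. Djackov, ``On a search model of false coins,'' in {\em Topics in Information Theory} (Keszthely, 1975), Colloq. Math. Soc. J\'anos Bolyai, vol.~16.
\bibitem{Alaoui} A.~El Alaoui, A.~Ramdas, F.~Krzakala, L.~Zdeborov\'a, and M.~I. Jordan, ``Decoding from pooled data: Sharp information-theoretic bounds,'' {\em SIAM J. Math. Data Sci.}, vol.~1, no.~1, 2019.
\bibitem{LSLM26} T.~Li, N.~Sangwan, X.~Li, and A.~Mazumdar, ``The noisy quantitative group testing problem,'' arXiv:2601.11797, 2026.
\bibitem{Chvatal} V.~Chv\'atal, ``Mastermind,'' {\em Combinatorica}, vol.~3, pp.~325--329, 1983.
\bibitem{JP19} Z.~Jiang and N.~Polyanskii, ``On the metric dimension of Cartesian powers of a graph,'' {\em J. Combin. Theory Ser. A}, vol.~165, pp.~1--14, 2019.
\bibitem{Martinsson} A.~Martinsson, ``Optimal schemes for combinatorial query problems with integer feedback,'' preprint, 2022.
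\bibitem{PPV10} Y.~Polyanskiy, H.~V. Poor, and S.~Verd\'u, ``Channel coding rate in the finite blocklength regime,'' {\em IEEE Trans. Inf. Theory}, vol.~56, no.~5, 2010.
\bibitem{Csiszar} I.~Csisz\'ar, ``I-divergence geometry of probability distributions and minimization problems,'' {\em Ann. Probab.}, vol.~3, no.~1, 1975.
\bibitem{KW97} J.~Kivinen and M.~K. Warmuth, ``Exponentiated gradient versus gradient descent for linear predictors,'' {\em Inform. and Comput.}, vol.~132, no.~1, 1997.
\bibitem{GW75} N.~T. Gaarder and J.~K. Wolf, ``The capacity region of a multiple-access discrete memoryless channel can increase with feedback,'' {\em IEEE Trans. Inf. Theory}, vol.~21, no.~1, 1975.
\bibitem{CL81} T.~M. Cover and C.~S.~K. Leung, ``An achievable rate region for the multiple-access channel with feedback,'' {\em IEEE Trans. Inf. Theory}, vol.~27, no.~3, 1981.
\bibitem{WM85} F.~M.~J. Willems and E.~C. van der Meulen, ``The discrete memoryless multiple-access channel with cribbing encoders,'' {\em IEEE Trans. Inf. Theory}, vol.~31, no.~3, 1985.
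\bibitem{Kramer} G.~Kramer, ``Feedback strategies for white Gaussian interference networks,'' {\em IEEE Trans. Inf. Theory}, vol.~48, no.~6, 2002.
\bibitem{KG06} G.~Kramer and M.~Gastpar, ``Dependence balance and the Gaussian multiaccess channel with feedback,'' in {\em Proc. IEEE Inf. Theory Workshop}, 2006.
\bibitem{XM88} G.-Z. Xiao and J.~L. Massey, ``A spectral characterization of correlation-immune combining functions,'' {\em IEEE Trans. Inf. Theory}, vol.~34, no.~3, 1988.
\bibitem{Pippenger} N.~Pippenger, ``An information-theoretic method in combinatorial theory,'' {\em J. Combin. Theory Ser. A}, vol.~23, pp.~99--104, 1977.
\end{thebibliography}
\end{document}
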